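\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\cl}{\overline}
\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\ang}[1]{\langle{#1}\rangle}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\alb}{\operatorname{alb}}
\renewcommand{\phi}{\varphi}

\title{One-cycles on products of varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ and $Y$ be arbitrary smooth projective varieties over a finite field of characteristic $p$, and let $C\subset X$ and $D\subset Y$ be complete intersection curves. We show that, after inverting an explicit integer, every one-cycle on $X\times Y$ is rationally equivalent to a cycle on $(C\times Y)\cup(X\times D)$. If $X$ and $Y$ are geometrically simply connected, then $CH_1(X\times Y)=CH_1(X)\oplus CH_1(Y)$ up to $p$-primary torsion. We deduce that numerically trivial one-cycles are torsion on every variety dominated by a product of surfaces with $b_1=0$, as conjectured by Beilinson, and that the motivic Bass conjecture holds away from $p$ for one-cycles on products of simply connected surfaces. No finite-dimensionality of motives and no case of the Tate conjecture is assumed.
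\end{abstract}

\maketitle

\section{Introduction}

Chow groups in characteristic zero can be very large, even with finite coefficients. For the Fermat cubic curve $E$, the group $CH_1(E^3_{\cl{\Q}})/\ell$ is infinite for all primes $\ell>5$, by theorems of Schoen \cite{schoen2002} and Scavia \cite{scavia}.

Over a finite field $k$ they are expected to be small. If $X$ is a smooth projective $k$-variety, the motivic Bass conjecture asserts that every $CH_i(X)$ is finitely generated, and a conjecture of Beilinson asserts that every numerically trivial class is torsion; see \cite{geisser,kahn}. Both statements are known for divisors and for zero-cycles. For one-cycles, the basic result is due to Soul\'e \cite{soule}.

\begin{thm}[Soul\'e]\label{soule-thm}
On a product of curves or an abelian variety over a finite field, every numerically trivial one-cycle is torsion in the Chow group.
\end{thm}

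Soul\'e uses the fact that Frobenius, viewed as a Chow correspondence, satisfies a polynomial equation. Kahn \cite{kahn} and Jannsen \cite{jannsen} extended his method to cycles of all dimensions on varieties which satisfy the Tate conjecture and whose motive is finite-dimensional in the sense of Kimura \cite{kimura}. Schoen \cite{schoen2002} showed that $CH_1(E^3)/\ell$ becomes finite in positive characteristic, and Scavia--Suzuki \cite{scavia-suzuki} recently obtained much finer results for this threefold. For rationally connected varieties one can instead deform curves; see Tian--Xu \cite{tian-xu}.

Neither method applies to a product of two arbitrary smooth surfaces in $\P^3$ of large degree, whose motives are not known to be finite-dimensional. Does the group of one-cycles on such a fourfold have finite rank? Is it finite modulo $\ell$? We show that the answer to both questions is yes, for $\ell\neq\on{char}(k)$. This comes from a result about all products.

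Let $k$ be a finite field of characteristic $p$. For a curve $C$ on a smooth projective $k$-variety $X$, intersection with $C$ gives a homomorphism $\lambda_C$ from the Picard variety of $X$ to its Albanese variety. It is an isogeny if $C$ is a complete intersection of ample divisors, and we then set
\[N(X,C)=p\cdot|\NS(X_{\cl{k}})_{\on{tors}}|\cdot\deg(\lambda_C).\]

\begin{thm}\label{thm-general}
Let $X$ and $Y$ be smooth projective $k$-varieties, and let $C\subset X$ and $D\subset Y$ be smooth curves which are complete intersections of ample divisors. Then the pushforward map
\[CH_1(C\times Y)\oplus CH_1(X\times D)\longrightarrow CH_1(X\times Y)\]
is surjective after inverting $N(X,C)N(Y,D)$.
\end{thm}

When the Picard varieties vanish, we get a K\"unneth formula.

\begin{thm}\label{thm-kunneth}
Let $X$ and $Y$ be smooth projective $k$-varieties, and let $\ell\neq p$ be a prime such that $H^1(X_{\cl{k}},\Z/\ell)=H^1(Y_{\cl{k}},\Z/\ell)=0$. Then the two projections induce an isomorphism
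\[CH_1(X\times Y)\otimes\Z_{(\ell)}\xrightarrow{\ \sim\ }(CH_1(X)\oplus CH_1(Y))\otimes\Z_{(\ell)}.\]
\end{thm}

The hypothesis holds for almost all $\ell$ if $b_1(X)=b_1(Y)=0$, and for all $\ell\neq p$ if $X$ and $Y$ are geometrically simply connected. The analogue of Theorem~\ref{thm-kunneth} over $\C$ fails. Indeed, if $Y$ is a surface with $p_g>0$, then by Mumford \cite{mumford} there are points $y,y'$ such that $y-y'$ has infinite order in $CH_0(Y)$, and then $C\times(y-y')$ has infinite order and trivial projections.

\begin{cor}\label{cor-bass}
Let $W=S_1\times\dots\times S_n$, where the $S_i$ are smooth projective $k$-surfaces with $b_1(S_i)=0$, and let $N=p\prod_i|\NS((S_i)_{\cl{k}})_{\on{tors}}|$. Then
\[CH_1(W)[1/N]\cong\bigoplus_i\Pic(S_i)[1/N]\]
is a finitely generated $\Z[1/N]$-module. Moreover, $CH_1(W_L)/\ell$ is finite for all primes $\ell\nmid N$ and all algebraically closed fields $L\supset k$.
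\end{cor}

\begin{cor}\label{cor-beilinson}
Let $V$ be a smooth projective $k$-variety. Suppose that $V_{\cl{k}}$ is the target of a dominant rational map from a product of smooth projective surfaces with $b_1=0$. Then every numerically trivial class in $CH_1(V)$ is torsion. In particular, $CH_1(V)$ has finite rank.
\end{cor}

This applies, for example, to the Hilbert schemes of points of every surface with $b_1=0$. The next corollary has no smoothness or cohomological hypothesis.

\begin{cor}\label{cor-affine}
If $U$ and $U'$ are affine $k$-varieties of dimension at least $2$, then $CH_1(U\times U')$ is a torsion group.
\end{cor}

\begin{cor}\label{cor-hypersurface}
Let $a,b\geq 2$, and let $W\subset\P^{a+b+1}_{\cl{k}}$ be a smooth hypersurface of degree $d\geq 2$ prime to $p$, with equation $f(x_0,\dots,x_a)=g(y_0,\dots,y_b)$. Then $CH_1(W)[1/pd]$ is free of rank one over $\Z[1/pd]$, generated by a line.
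\end{cor}

These results do not settle the two conjectures for one-cycles in general. In particular, Theorem~\ref{thm-general} says nothing when one factor is a curve, and we do not control the torsion at the inverted primes.

\medskip

The proof uses the Frobenius of one factor of a product. The part of the class of a curve $Z\to X\times Y$ which does not come from the factors is killed by the characteristic polynomial of the Jacobian of $Z$, evaluated at this partial Frobenius. This is Soul\'e's argument, applied to $Z\times Z$ rather than to $X\times Y$. Now move $Z$ in a pencil. Its class stays the same but the polynomial changes, and we show that the polynomials of the moving parts of the Jacobians generate the unit ideal. What remains is a formula for the class in terms of the fixed part of the Jacobians (Proposition~\ref{relation}). The formula is not linear in the class of $Z$, and comparing two pencils gives the theorems.

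The coprimality statement, Proposition~\ref{eigenvalues}, is a variant for pencils of curves of Deligne's gcd theorem \cite[Th\'eor\`eme 4.5.1]{deligne} and of its use modulo $\ell$ by Gabber \cite{gabber}; we give a direct proof which works for all $\ell\neq p$. Schoen \cite{schoen1998} applied the Chebotarev theorem in Lefschetz pencils to the integral Tate conjecture. The correspondence $\sigma$ of Section~\ref{sec-correspondences} is modeled on the Picard projector of Murre \cite{murre}.

\subsection*{Notation}
Throughout, $k$ is a finite field of characteristic $p$, $\cl{k}$ is an algebraic closure, and $k_n\subset\cl{k}$ is the extension of degree $n$. We fix a prime $\ell\neq p$, set $\Lambda=\Z_{(\ell)}$, and write $M_\Lambda=M\otimes\Lambda$ for an abelian group $M$.

Varieties are separated, geometrically integral and of finite type. We write $CH_i(V)$ for the Chow group of $i$-dimensional cycles on $V$, and $|\theta|$ for the support of a cycle $\theta$. Cohomology is \'etale cohomology. For an abelian variety $A$, we write $A[\ell]$ for $A(\cl{k})[\ell]$.

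By the Lang--Weil estimates, a $k$-variety $V$ has a $k_n$-point for all large $n$. If $\ell\nmid n$, the map $CH_i(V)_\Lambda\to CH_i(V_{k_n})_\Lambda$ is injective, by a norm argument. We will use these facts to enlarge $k$. If $V$ is smooth and projective, the degree zero subgroup of $CH_0(V_{\cl{k}})$ is generated by images of groups of $\cl{k}$-points of Jacobians, so it is divisible and torsion.

\section{Frobenius eigenvalues in a Lefschetz pencil}

\subsection{Transvections}
Let $M$ be a finite-dimensional $\F_\ell$-vector space with a non-degenerate alternating form. For $\delta\in M$, let $T_\delta(x)=x+\ang{x,\delta}\delta$.

\begin{lemma}\label{transvections}
Let $G\subset\on{Sp}(M)$ be a subgroup such that $R=\{\delta\in M: T_\delta\in G\}$ spans $M$. Let $\phi$ be a symplectic similitude of $M$ which normalizes $G$, and let $\alpha\in\cl{\F}_\ell$. Then some element of $G\phi$ does not have the eigenvalue $\alpha$.
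\end{lemma}

\begin{proof}
We may assume that $\alpha\neq0$. We work in $\cl{M}=M\otimes\cl{\F}_\ell$. Replace $\phi$ by an element of $G\phi$ for which $K=\on{Ker}(\phi-\alpha)$ has minimal dimension, and let $I=\on{Im}(\phi-\alpha)$. If a similitude $\psi$ normalizes $G$, then $T_{\psi\delta}$ is a power of $\psi T_\delta\psi^{-1}$. Hence $R$ is stable under $G$ and $\phi$. Let $R_1=R\setminus K^\perp$, and let $M_1\subset\cl{M}$ be its span.

We first show that $M_1\subset I$. Suppose that $\delta\in R_1$ does not lie in $I$. If $x$ is in the kernel of $T_\delta\phi-\alpha$, then
\[(\phi-\alpha)x=-\ang{\phi x,\delta}\delta,\]
and both sides vanish because $\delta\notin I$. So this kernel is contained in $K\cap\delta^\perp\subsetneq K$, contradicting the choice of $\phi$.

Next, let $\delta\in R\setminus M_1$, so that $\delta\in K^\perp$. For $\delta_1\in R_1$, the vector $T_\delta(\delta_1)=\delta_1+\ang{\delta_1,\delta}\delta$ lies in $R$ and not in $K^\perp$. It therefore lies in $M_1$, which forces $\ang{\delta_1,\delta}=0$. Thus the span $M_2$ of $R\setminus M_1$ is contained in $M_1^\perp\cap K^\perp$. Since $M_1+M_2=\cl{M}$, counting dimensions gives $M_2=M_1^\perp$ and $\cl{M}=M_1\oplus M_2$. It follows that $K\subset M_2^\perp=M_1$.

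Finally, $\phi$ preserves $R_1$, hence $M_1$ and $M_2$. As $M_1\subset I$, the map $\phi-\alpha$ is surjective on $M_1$. It is then injective on $M_1$, and so $K=0$.
\end{proof}

\subsection{Lefschetz pencils}
Let $S$ be a smooth projective $k$-surface. A pencil of very ample divisors on $S$ is a \emph{Lefschetz pencil} if its base locus is finite and \'etale, its general member is smooth, and each singular geometric member has a single singular point, which is a node. If $H$ is very ample and $m\geq2$, the Lefschetz pencils form a dense open subset of the Grassmannian of pencils in $|mH|$, in every characteristic \cite[XVII, 2.5]{sga7}.

\begin{lemma}\label{two-pencils}
Let $H_1$ and $H_2$ be very ample divisors on $S$, and let $m\geq2$. After an extension of $k$ of degree prime to $\ell$, there are Lefschetz pencils in $|mH_1|$ and in $|mH_2|$ with a common rational base point.
\end{lemma}

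\begin{proof}
The triples $(o,\Pi_1,\Pi_2)$, where $\Pi_j$ is a pencil in $|mH_j|$ with base point $o$, are parametrized by a fiber product of two Grassmann bundles over $S$. This variety surjects onto both Grassmannians of pencils. So the triples in which both pencils are Lefschetz form a dense open subvariety, and this has a $k_n$-point for all large $n$.
\end{proof}

Fix a Lefschetz pencil $(Z_t)_{t\in\P^1}$ on $S$, defined over $k$. Let $U\subset\P^1_k$ be the locus of smooth members, and let $J_t$ be the Jacobian of $Z_t$ for $t\in U$. Let $M_t\subset J_t[\ell]$ be the orthogonal complement, for the Weil pairing, of the image of $H^1(S_{\cl{k}},\mu_\ell)$.

\begin{prop}\label{eigenvalues}
Suppose that the Weil pairing is non-degenerate on the spaces $M_t$, and let $\alpha\in\cl{\F}_\ell$. For all sufficiently large $n$, there is $t\in U(k_n)$ such that $\alpha^n$ is not an eigenvalue on $M_t$ of the Frobenius endomorphism of $J_t$ over $k_n$.
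\end{prop}

\begin{proof}
Let $f\colon\tilde{S}\to\P^1_{\cl{k}}$ be the fibration obtained by blowing up the base points in $S_{\cl{k}}$. Let $\eta$ be a geometric generic point of $U$, and let $G$ be the image of $\pi_1(U_{\cl{k}},\eta)$ in the automorphism group of $J_\eta[\ell]=H^1(Z_\eta,\mu_\ell)$. We identify $\mu_\ell(\cl{k})$ with $\F_\ell$.

We recall the Picard--Lefschetz formula \cite[XV, 3.4]{sga7}, which in relative dimension one has the same form in all characteristics. For each singular member $Z_s$ there is a vanishing cycle $\delta_s\in J_\eta[\ell]$ such that the image of an inertia group at $s$ is generated by $T_{\delta_s}$, and such that specialization identifies $H^1(Z_s,\mu_\ell)$ with $\delta_s^\perp$.

Since $\delta_s^\perp$ is also the space of inertia invariants, we get
\[J_\eta[\ell]^G=H^0(\P^1_{\cl{k}},R^1f_*\mu_\ell).\]
The morphism $f$ has connected fibers and a section, so by the Leray spectral sequence this group is $H^1(\tilde{S},\mu_\ell)=H^1(S_{\cl{k}},\mu_\ell)$. As $\P^1_{\cl{k}}$ is simply connected, $G$ is generated by the conjugates of the $T_{\delta_s}$. Hence the $G$-conjugates of the $\delta_s$ span the orthogonal complement of $J_\eta[\ell]^G$, which is $M_\eta$.

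The $M_t$ are the stalks of a locally constant sheaf on $U$, and $\pi_1(U,\eta)$ acts on $M_\eta$ by similitudes. The elements of degree $n$ act through a coset of $G|_{M_\eta}$. By Lemma~\ref{transvections}, this coset contains an element without the eigenvalue $\alpha^n$. By the Chebotarev theorem \cite{lang}, for all large $n$ every element of the coset is conjugate to the arithmetic Frobenius at some $t\in U(k_n)$. The latter acts on $J_t[\ell]$ as the Frobenius endomorphism.
\end{proof}

\section{Correspondences and the Picard variety}\label{sec-correspondences}

In this section all varieties are smooth and projective over $k$.

\subsection{Correspondences}
We use the calculus of correspondences of \cite[\S16.1]{fulton}. A cycle class on $V_1\times V_2$ is a correspondence from $V_1$ to $V_2$, and $\alpha^t$ is the transpose of $\alpha$. For a morphism $f$, we write $f_*$ for the class of its graph and $f^*$ for the transpose. Thus
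\[g_*\circ\alpha\circ f^*=(f\times g)_*\alpha,\qquad g^*\circ\beta\circ f_*=(f\times g)^*\beta.\]
For $z\in CH_1(V)$, let $\Delta_z\in CH_1(V\times V)$ be the pushforward of $z$ along the diagonal. It is symmetric, and
\begin{equation}\label{delta-formulas}
f_*\circ\Delta_z\circ f^*=\Delta_{f_*z},\qquad \alpha\circ\Delta_z=\on{pr}_1^*z\cdot\alpha.
\end{equation}
In particular, if $Z$ is a curve and $i\colon Z\to V$ is a morphism, then $i_*\circ i^*=\Delta_{i_*[Z]}$. If $V=X\times Y$, with projections $p_X$ and $p_Y$, then
\begin{equation}\label{recover}
p_{Y*}\circ\Delta_z\circ p_X^*=z.
\end{equation}
We let $\Pic^0(B;V)\subset\Pic(B\times V)$ be the group of classes $u$ whose restriction $u_b$ to $\{b\}\times V$ is algebraically trivial for all $b\in B(\cl{k})$.

\subsection{Good cycles}
Let $P_V=(\Pic^0_{V/k})_{\on{red}}$ be the Picard variety of $V$, and let $A_V$ be its dual, the Albanese variety. A one-cycle $\theta$ on $V$ defines a homomorphism
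\[\lambda_\theta\colon P_V\to A_V,\qquad L\mapsto\alb(c_1(L)\cdot\theta).\]
Indeed, write $\theta_{\cl{k}}=\sum m_j(i_j)_*[Z_j]$, where $Z_j$ is a smooth curve with Jacobian $J_j$. Then $\lambda_\theta=\sum m_j(i_j)_*i_j^*$, and $i_j^*\colon P_V\to J_j$ and $(i_j)_*\colon J_j\to A_V$ are dual homomorphisms, up to sign. The map $\lambda_\theta$ is additive in $\theta$ and depends only on its class in $CH_1(V)$.

\begin{defin}
A one-cycle $\theta$ on $V$ is \emph{$\ell$-good} if $H^1(V_{\cl{k}},\mu_\ell)=P_V[\ell]$ and $\lambda_\theta\colon P_V[\ell]\to A_V[\ell]$ is bijective.
\end{defin}

Equivalently, $\NS(V_{\cl{k}})$ has no $\ell$-torsion and $\lambda_\theta$ is an isogeny of degree prime to $\ell$. If $H^1(V_{\cl{k}},\mu_\ell)=0$, the zero cycle is $\ell$-good.

\begin{lemma}\label{isogeny}
Let $\theta$ be an effective one-cycle on $V$. Suppose that $\theta\cdot h^*\mc{O}(1)>0$ for every non-constant morphism $h$ from $V_{\cl{k}}$ to a projective space. Then $\lambda_\theta$ is an isogeny.
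\end{lemma}

\begin{proof}
Let $A'$ be the cokernel of $\prod J_j\to A_V$. The map $V_{\cl{k}}\to A'$ contracts every $Z_j$, so it is constant, and $A'=0$. Dually, $P_V\to\prod J_j$ has finite kernel. As the $m_j$ are positive, $\lambda_\theta$ is up to sign the pullback of a polarization of $\prod J_j$, hence an isogeny.
\end{proof}

The lemma applies to a complete intersection of ample divisors, since such a curve has positive intersection number with every non-zero effective divisor.

\subsection{The correspondences $\mc{E}$ and $\sigma$}\label{sec-sigma}
Let $\theta$ be an $\ell$-good cycle on $V$, and let $v\in V(k)$. Let $a\colon V\to A_V$ be the Albanese morphism with $a(v)=0$, and let $\mc{P}$ be the Poincar\'e bundle on $P_V\times V$ which is trivial on $P_V\times\{v\}$. Let $r=\deg(\lambda_\theta)$, and let $\nu\colon A_V\to P_V$ be the isogeny with $\nu\lambda_\theta=r$. We define
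\[\mc{E}=\tfrac{1}{r}\,(\nu a\times\on{id})^*\mc{P}\in\Pic(V\times V)_\Lambda.\]
This class depends only on $\lambda_\theta$ and $v$. The line bundle $(\nu a\times\on{id})^*\mc{P}$ is trivial on $\{v\}\times V$ and on $V\times\{v\}$, so both $\mc{E}$ and $\mc{E}^t$ lie in $\Pic^0(V;V)_\Lambda$. Let $c\colon V\to V$ be the constant map with value $v$, and set
\[\sigma=c^*+\mc{E}\circ\Delta_\theta\in CH_{\dim V}(V\times V)_\Lambda.\]
These constructions commute with finite extensions of $k$.

\begin{lemma}\label{sigma-identity}
We have $\sigma\circ u=u$ in $\Pic(B\times V)_\Lambda$ for all $B$ and all $u\in\Pic^0(B;V)$.
\end{lemma}

\begin{proof}
Consider the divisor class $u'=((\nu a\times\on{id})^*\mc{P})\circ\Delta_\theta\circ u$ on $B\times V$. It is trivial on $B\times\{v\}$. For $b\in B(\cl{k})$, its restriction to $\{b\}\times V$ is
\[\nu(\alb(u_b\cdot\theta))=\nu\lambda_\theta(u_b)=ru_b.\]
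The class $r(u-c^*\circ u)$ has the same restrictions. By the seesaw principle it is equal to $u'$.
\end{proof}

\section{A relation on the diagonal}

For a divisor $H$ on a K3 surface, Beauville and Voisin \cite{beauville-voisin} used rational curves to prove that $\Delta_H=H\times o+o\times H$ for a suitable point $o$. The following proposition gives a relation of the same kind on every surface over a finite field, with a correction term which comes from the Picard variety.

\begin{prop}\label{relation}
Let $W$ be a smooth projective $k$-variety.
\begin{itemize}
\item[--] Let $S$ be a smooth projective $k$-surface, and let $g\colon S\to W$ be a morphism which induces an isomorphism $H^1(W_{\cl{k}},\mu_\ell)\cong H^1(S_{\cl{k}},\mu_\ell)$.
\item[--] Let $H$ be the class of a Lefschetz pencil on $S$ with a base point $o\in S(k)$, and set $w=g(o)$.
\item[--] Suppose that $\xi=g_*H$ is $\ell$-good, and let $\mc{E}$ be attached to $\xi$ and $w$.
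\end{itemize}
Then, in $CH_1(W\times W)_\Lambda$,
\[\Delta_\xi=\xi\times w+w\times\xi+\Delta_\xi\circ\mc{E}\circ\Delta_\xi.\]
\end{prop}

\begin{proof}
Let $\gamma$ be the left side minus the right side. Let $F$ be the Frobenius endomorphism of $W$ over $k$, and let $\Phi=(\on{id}\times F)_*$, acting on $CH_1(W\times W)_\Lambda$. Define the ideal
\[I=\{Q\in\Lambda[T]: Q(\Phi)\gamma=0\}.\]
We will show that $1\in I$.

Let $n$ be prime to $\ell$, and let $Z=Z_t$ be a smooth member of the pencil, with $t\in U(k_n)$. We work over $k_n$ for the moment. Let $J$ be the Jacobian of $Z$, and let $i\colon Z\to W_{k_n}$ be the restriction of $g$. Then $i(o)=w$ and $i_*[Z]=\xi$, so the composite $i_*i^*\colon P_W\to J\to A_W$ is $\lambda_\xi$. Therefore
\[e=i^*\lambda_\xi^{-1}i_*\in\on{End}(J)_\Lambda\]
is an idempotent. Its image on $J[\ell]$ is $i^*P_W[\ell]$, which by our hypotheses is the image of $H^1(S_{\cl{k}},\mu_\ell)$. Its kernel on $J[\ell]$ is the kernel of $i_*$. By duality this is the orthogonal complement of $i^*P_W[\ell]$, namely $M_t$. In particular, the Weil pairing is non-degenerate on $M_t$.

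Let $J'\subset J$ be the image of the endomorphism $\deg(\lambda_\xi)(1-e)$, and let $Q_t\in\Z[T]$ be the characteristic polynomial of the Frobenius of $J'$ over $k_n$. If $F_J$ denotes the Frobenius of $J$, then
\begin{equation}\label{cayley-hamilton}
Q_t(F_J)(1-e)=0.
\end{equation}
The Tate module of $J'$ is $(1-e)T_\ell J$, so $Q_t$ reduces modulo $\ell$ to the characteristic polynomial of $F_J$ on $M_t$.

Recall that the action of correspondences on $J$ identifies $\on{End}(J)$ with the group of divisor classes on $Z\times Z$ which are trivial on $\{o\}\times Z$ and on $Z\times\{o\}$; see \cite[Corollary 6.3]{milne}. The identity corresponds to the diagonal minus $Z\times o+o\times Z$. By the definition of $\mc{E}$, the idempotent $e$ corresponds to $(i\times i)^*\mc{E}=i^*\circ\mc{E}\circ i_*$. Let $\epsilon\in\Pic(Z\times Z)_\Lambda$ correspond to $1-e$. Since $i_*\circ i^*=\Delta_\xi$ as correspondences, we obtain
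\[(i\times i)_*\epsilon=\gamma_{k_n}.\]

The Frobenius $F_Z$ of $Z$ over $k_n$ fixes $o$ and pulls it back to a multiple of $o$. Hence $(\on{id}\times F_Z)_*$ preserves the above group of divisor classes, and it acts there as left multiplication by $F_J$. Moreover $i\circ F_Z=F^n\circ i$. Pushing (\ref{cayley-hamilton}) forward along $i\times i$, we find that $Q_t(\Phi^n)\gamma$ vanishes over $k_n$. Since $\ell\nmid n$, it vanishes over $k$. We have shown that
\begin{equation}\label{in-ideal}
Q_t(T^n)\in I\quad\text{for all $n$ prime to $\ell$ and all $t\in U(k_n)$.}
\end{equation}

These polynomials are monic, so $\Lambda[T]/I$ is a finitely generated $\Lambda$-module. If it is non-zero, then by Nakayama's lemma it admits a ring homomorphism to $\cl{\F}_\ell$. Let $\alpha$ be the image of $T$. By (\ref{in-ideal}), $\alpha^n$ is an eigenvalue of Frobenius on $M_t$ for all $n$ prime to $\ell$ and all $t\in U(k_n)$. This contradicts Proposition~\ref{eigenvalues}. Thus $1\in I$ and $\gamma=0$.
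\end{proof}

\section{Negligible cycles}

Let $X$ and $Y$ be smooth projective $k$-varieties, and let $W=X\times Y$.

\begin{defin}
A class $z\in CH_1(X\times Y)_\Lambda$ is \emph{negligible} if, for every finite extension $k'/k$ and every smooth projective $k'$-variety $B$, we have
\[z\circ u=0\quad\text{for all }u\in\Pic^0(B;X_{k'}),\qquad z^t\circ u'=0\quad\text{for all }u'\in\Pic^0(B;Y_{k'})\]
in Chow groups with coefficients in $\Lambda$.
\end{defin}

\begin{lemma}\label{negligible-properties}
Suppose that $X$ and $Y$ have $k$-points. Let $z$ be a one-cycle on $W$ whose class in $CH_1(W)_\Lambda$ is negligible. Then, with coefficients in $\Lambda$:
\begin{enumerate}
\item[(i)] $p_{X*}z=0$ and $p_{Y*}z=0$;
\item[(ii)] $p_{X*}\circ\Delta_z\circ u=0$ and $p_{Y*}\circ\Delta_z\circ u=0$ for all $k'$, all $B$ and all $u\in\Pic^0(B;W_{k'})$;
\item[(iii)] $\lambda_z=0$.
\end{enumerate}
\end{lemma}

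\begin{proof}
By symmetry, in (i) and (ii) it is enough to treat $p_Y$.

(i) Take $B=\P^1$ and $u=[\{0\}\times X]$. Then $z\circ u=[0]\times p_{Y*}z$. Now push forward to $Y$.

(ii) We have $P_W=P_X\times P_Y$. By the seesaw principle, $u=p_X^*\circ u_1+p_Y^*\circ u_2$ with $u_1\in\Pic^0(B;X_{k'})$ and $u_2\in\Pic^0(B;Y_{k'})$. By (\ref{delta-formulas}), (\ref{recover}) and (i),
\[p_{Y*}\circ\Delta_z\circ u=z\circ u_1+\Delta_{p_{Y*}z}\circ u_2=0.\]

(iii) Let $L\in P_W(\cl{k})$. By (ii), with $B$ a point, both projections of the zero-cycle $c_1(L)\cdot z$ have finite order prime to $\ell$. Since $A_W=A_X\times A_Y$, so does $\lambda_z(L)$. Hence $\lambda_z$ kills all points of $\ell$-power order, and these are dense in $P_W$.
\end{proof}

\begin{lemma}\label{surface}
Let $z_1,\dots,z_s$ be one-cycles on $W$. There are a smooth projective $k$-surface $S$, a morphism $g\colon S\to W$ inducing an isomorphism $H^1(W_{\cl{k}},\mu_\ell)\cong H^1(S_{\cl{k}},\mu_\ell)$, and divisors $\tilde{z}_j$ on $S$ with $g_*\tilde{z}_j=z_j$.
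\end{lemma}

\begin{proof}
Let $Z$ be the normalization of the union of the $|z_j|$. Choosing a closed embedding $Z\subset\P^r$ with $r\geq3$, we embed $Z$ in $W\times\P^r$. By Poonen's Bertini theorem \cite[Theorem 1.1]{poonen}, a smooth one-dimensional closed subscheme of a smooth projective $k$-variety of dimension at least $3$ lies in a smooth hypersurface section defined over $k$. Applying this repeatedly, we find a smooth complete intersection surface $S\subset W\times\P^r$ containing $Z$. By the weak Lefschetz theorem, $S$ is geometrically connected and the projection $g\colon S\to W$ induces an isomorphism on $H^1$. The $\tilde{z}_j$ are combinations of components of $Z$.
\end{proof}

\begin{prop}\label{negligible-zero}
Suppose that $X$ and $Y$ carry $\ell$-good cycles $\theta_X$ and $\theta_Y$. Then every negligible class in $CH_1(X\times Y)_\Lambda$ is zero.
\end{prop}

\begin{proof}
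We may replace $k$ by extensions of degree prime to $\ell$, and we may assume that the class is represented by an integral cycle $z$. Choose $x\in X(k)$ and $y\in Y(k)$. The cycle $\theta=\theta_X\times y+x\times\theta_Y$ on $W$ is $\ell$-good, by the K\"unneth formula for $H^1$ and because $\lambda_\theta=\lambda_{\theta_X}\times\lambda_{\theta_Y}$.

Apply Lemma~\ref{surface} to $\theta$ and $z$. We get $g\colon S\to W$ and divisors $\tilde{\theta}$ and $\tilde{z}$. Choose a divisor $H_0$ on $S$ which is so ample that
\[H_1=\tilde{\theta}+\ell H_0,\qquad H_2=\tilde{\theta}+\tilde{z}+\ell H_0\]
are very ample. Choose $m\geq2$ prime to $\ell$. By Lemma~\ref{two-pencils}, we may assume that $|mH_1|$ and $|mH_2|$ contain Lefschetz pencils with a common base point $o\in S(k)$. Set $w=g(o)$ and $\xi_j=mg_*H_j$, so that $\xi_2-\xi_1=mz$.

On $P_W[\ell]$ we have $\lambda_{\xi_1}=m\lambda_\theta$, so $\xi_1$ is $\ell$-good. By Lemma~\ref{negligible-properties}(iii), $\lambda_{\xi_2}=\lambda_{\xi_1}$. Hence $\xi_2$ is $\ell$-good too, and the same class $\mc{E}$ is attached to $(\xi_1,w)$ and to $(\xi_2,w)$. Apply Proposition~\ref{relation} to both pencils, subtract, and divide by $m$:
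\begin{equation}\label{difference}
\Delta_z=z\times w+w\times z+\Delta_z\circ\mc{E}\circ\Delta_{\xi_2}+\Delta_{\xi_1}\circ\mc{E}\circ\Delta_z.
\end{equation}

Now compose (\ref{difference}) with $p_{Y*}$ on the left and with $p_X^*$ on the right. By (\ref{recover}), the left side becomes $z$. The first two terms on the right become zero by Lemma~\ref{negligible-properties}(i). Since $\mc{E}$ and $\mc{E}^t$ lie in $\Pic^0(W;W)_\Lambda$, Lemma~\ref{negligible-properties}(ii) gives
\[p_{Y*}\circ\Delta_z\circ\mc{E}=0,\qquad \mc{E}\circ\Delta_z\circ p_X^*=(p_{X*}\circ\Delta_z\circ\mc{E}^t)^t=0.\]
So the last two terms also become zero, and $z=0$ in $CH_1(W)_\Lambda$.
\end{proof}

\section{Proof of Theorems \ref{thm-general} and \ref{thm-kunneth}}

\begin{prop}\label{support}
Let $X$ and $Y$ be smooth projective $k$-varieties with $\ell$-good cycles $\theta_X$ and $\theta_Y$, and let $x\in X(k)$ and $y\in Y(k)$. Then $CH_1(X\times Y)_\Lambda$ is generated by cycles supported on $(|\theta_X|\cup\{x\})\times Y$ or on $X\times(|\theta_Y|\cup\{y\})$.
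\end{prop}

\begin{proof}
Let $\sigma_X$ and $\sigma_Y$ be the correspondences of Section~\ref{sec-sigma}, and let $z\in CH_1(X\times Y)_\Lambda$. By Lemma~\ref{sigma-identity}, the class $(1-\sigma_Y^t)\circ z\circ(1-\sigma_X)$ is negligible. It vanishes by Proposition~\ref{negligible-zero}. Thus
\[z=z\circ\sigma_X+\sigma_Y^t\circ z',\qquad\text{where }z'=z\circ(1-\sigma_X).\]
By (\ref{delta-formulas}),
\[z\circ\sigma_X=x\times p_{Y*}z+p_X^*\theta_X\cdot(z\circ\mc{E}),\]
which is supported on $(|\theta_X|\cup\{x\})\times Y$. The same computation for $(z')^t\circ\sigma_Y$ shows that $\sigma_Y^t\circ z'$ is supported on $X\times(|\theta_Y|\cup\{y\})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-general}]
It is enough to prove surjectivity after tensoring with $\Lambda$, for each prime $\ell$ not dividing $N(X,C)N(Y,D)$. For such $\ell$, the cycles $[C]$ and $[D]$ are $\ell$-good. By a norm argument we may replace $k$ by an extension of degree prime to $\ell$, and so assume that there are points $x\in C(k)$ and $y\in D(k)$. Now apply Proposition~\ref{support}.
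\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-kunneth}]
By the Lang--Weil estimates, $X$ and $Y$ have zero-cycles $x$ and $y$ of degree one. The class $z_1\times y+x\times z_2$ maps to $(z_1,z_2)$, which proves surjectivity. For injectivity we may enlarge $k$ and take $x$ and $y$ to be rational points. By Proposition~\ref{support} with $\theta_X=0$ and $\theta_Y=0$, every class has the form $z_1\times y+x\times z_2$, and so is determined by its image.
\end{proof}

Passing to the limit over finite subfields, we see that Theorem~\ref{thm-kunneth} and Proposition~\ref{support} also hold over $\cl{k}$.

\begin{proof}[Proof of Corollary \ref{cor-bass}]
If $\ell\nmid N$, then $H^1(-,\Z/\ell)$ vanishes for every product of the $(S_i)_{\cl{k}}$. The isomorphism follows from Theorem~\ref{thm-kunneth} by induction on $n$, both over $k$ and over $\cl{k}$. The groups $\Pic(S_i)\subset\Pic((S_i)_{\cl{k}})=\NS((S_i)_{\cl{k}})$ are finitely generated. Finally, Chow groups modulo $\ell$ do not change under extensions of algebraically closed fields \cite{lecomte}, so $CH_1(W_L)/\ell\cong\bigoplus_i\NS((S_i)_{\cl{k}})/\ell$.
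\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-beilinson}]
We may work over $\cl{k}$ and with rational coefficients. Let $f\colon W\dashrightarrow V$ be dominant, where $W=\prod S_i$ is as in the statement. A numerically trivial one-cycle on $W$ projects to numerically trivial divisors on the $S_i$. These are torsion because $b_1(S_i)=0$. By Corollary~\ref{cor-bass}, the conclusion therefore holds for $W$.

Let $\Gamma\subset W\times V$ be the closure of the graph of $f$. Choose a closed point, of degree $m$ say, in the generic fiber of $f$ on its domain of definition, and let $\Gamma'\subset V\times W$ be its closure. Then $\Gamma\circ\Gamma'$ agrees with $m$ times the diagonal over the generic point of the first factor of $V\times V$. By the localization sequence, the difference is supported on $E\times V$ for a divisor $E\subset V$. Let $\tilde{E}$ be a disjoint union of smooth projective alterations of the components of $E$, which exist by \cite{dejong}, and let $j\colon\tilde{E}\to V$ be the induced map. Then
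\[m\cdot\on{id}=\Gamma\circ\Gamma'+\Theta\circ j^*\]
for some $\Theta\in CH_{\dim V}(\tilde{E}\times V)\otimes\Q$.

Let $z\in CH_1(V)$ be numerically trivial. Then $\Gamma'_*z$ is numerically trivial, hence torsion. The zero-cycle $j^*z$ has degree zero on every component of $\tilde{E}$, hence is torsion. So $z$ is torsion. The last assertion follows because cycles modulo numerical equivalence form a group of finite rank.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-affine}]
We may again work over $\cl{k}$. Embed $U$ as a closed subvariety of an affine space, and let $\cl{U}$ be its projective closure. Let $f\colon X\to\cl{U}$ be an alteration with $X$ smooth and projective. Let $E\subset X$ be the pullback of the hyperplane at infinity, and let $d=\dim X\geq2$. Cutting $E$ with the pullbacks of $d-2$ general hyperplanes gives an effective one-cycle $\theta_X$, supported on $E$, of class $E^{d-1}$.

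We check the hypothesis of Lemma~\ref{isogeny}. Let $h$ be a non-constant morphism from $X$ to a projective space. There is an effective divisor $H\in|h^*\mc{O}(1)|$ through a point at which $f$ is quasi-finite. Then $\theta_X\cdot H=\deg(f_*H)>0$. Hence $\theta_X$ is $\ell$-good for almost all $\ell$.

Define $Y$, $E'$ and $\theta_Y$ in the same way from $U'$, and choose $x\in E$ and $y\in E'$. By Proposition~\ref{support} and the localization sequence, the group $CH_1((X-E)\times(Y-E'))\otimes\Q$ vanishes. It surjects onto $CH_1(U\times U')\otimes\Q$, because $(X-E)\times(Y-E')\to U\times U'$ is proper and surjective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-hypersurface}]
We use the construction that Shioda and Katsura \cite{shioda-katsura} applied to Fermat varieties. The hypersurfaces
\[X=\{f(x)=u^d\}\subset\P^{a+1},\qquad Y=\{g(y)=v^d\}\subset\P^{b+1}\]
are smooth, and so are their hyperplane sections $X_0=\{u=0\}$ and $Y_0=\{v=0\}$. We view $X_0\subset\P^a$ and $Y_0\subset\P^b$ as subvarieties of $W$. For $x\in X_0$ and $y\in Y_0$, let $L_{x,y}\subset W$ be the line through $x$ and $y$. Let $h\in CH_1(W)$ be the class of a plane section.

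Since $a,b\geq2$, Theorem~\ref{thm-kunneth} applies to $X$ and $Y$ for all $\ell\neq p$. So every class in $CH_1(X\times Y)[1/p]$ has the form $z_1\times y+x\times z_2$, where we may take $x\in X_0$ and $y\in Y_0$. It follows that $CH_1(\{f=1\}\times\{g=1\})[1/p]=0$. The map $(x,y)\mapsto(x:y)$ from this affine variety to $W^\circ=W\cap\{f\neq0\}$ is finite \'etale of degree $d$. Therefore $CH_1(W^\circ)[1/pd]=0$.

The complement of $W^\circ$ is the union of the lines $L_{x,y}$. It is obtained from a $\P^1$-bundle over $X_0\times Y_0$ by contracting two sections onto $X_0$ and $Y_0$, and each of its curves lifts birationally to this bundle. By the projective bundle formula, $CH_1(W)[1/pd]$ is thus generated by the lines $L_{x,y}$ and by the curves $Z\subset X_0$.

The choice of a vector $y$ with $g(y)=1$ embeds $X$ as a linear section of $W$. The projection $\pi\colon X\to\P^a$ is flat of degree $d$ and totally ramified along $X_0$, and the preimage of a line is a plane section. Hence $d[Z]=\pi^*\pi_*[Z]$ has class $\deg(Z)h$ in $W$.

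It remains to compare the lines. The class $(x-x')\times(y-y')$ vanishes in $CH_0(X_0\times Y_0)$, because the first factor is divisible and the second is torsion. So $[L_{x,y}]-[L_{x',y}]$ does not depend on $y$. If $y_1+\dots+y_d$ is the intersection of $Y_0$ with a line, then $\sum_j[L_{x,y_j}]=h$ for all $x$. Therefore $d([L_{x,y}]-[L_{x',y}])=0$. By symmetry, all the $L_{x,y}$ have the same class $L$ after inverting $d$, and $h=dL$. Thus $L$ generates $CH_1(W)[1/pd]$. Since it has degree one, it generates freely.
\end{proof}

\end{document}
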